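# Dieudonné theory and the crystalline cohomology ring of a finite group scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mondal showed that the Dieudonné module of a finite commutative $p$-group scheme $G$ is $H^2_{\rm crys}(BG)$. We study the whole cohomology ring of $BG$, without assuming that $G$ is commutative. We prove that the de Rham and crystalline cohomology rings are finitely generated, and that the same holds for prismatic cohomology over a $p$-adic ring of integers. We then determine the geometric points of the spectrum of the de Rham and crystalline rings. They are obtained by gluing the Dieudonné modules of the commutative subgroup schemes killed by $p$. For a constant group this is Quillen's stratification, and for a group of height one it is the whole Lie algebra.

## 1. Introduction

### Previous results

Mondal [M1] identified $H^2_{\rm crys}(BG)$ with the Dieudonné module of a finite commutative $p$-group scheme $G$. This approach led to the classification of commutative finite flat $p$-group schemes by $F$-gauges, over quasisyntomic bases [M2] and then over all $p$-adic bases (Madapusi–Mondal [MM]).

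The stack $BG$ also makes sense for noncommutative $G$, but much less is known about its $p$-adic cohomology. Each individual cohomology group is finitely generated (Kubrak–Prikhodko [KP]), and the ring has been computed for particular groups [To, ABM]. For reductive $G$, Petrov [Pe] proved Hodge-to-de Rham degeneration, which together with [TK] gives finite generation in that case. For finite group schemes, degeneration already fails for $\alpha_p$ [ABM].

For abstract finite groups, the two basic structure theorems are finite generation of cohomology (Golod, Venkov, Evens) and Quillen's description of its spectrum [Qu]. Their analogues for the *coherent* cohomology $H^*(BG,\mathcal O)$ of a finite group scheme are due to Friedlander–Suslin [FS], Suslin–Friedlander–Bendel [SFB] and Friedlander–Pevtsova [FP]. For general bases see van der Kallen [vdK] and Lau [La]. To my knowledge neither theorem was known for the de Rham or crystalline cohomology of a general finite group scheme. We prove both.

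### New results

Group schemes are not assumed commutative.

**Theorem A.** Let $k$ be a perfect field of characteristic $p$, and let $W=W(k)$.

1. If $GL_n$ acts on a smooth affine $k$-scheme $Y$, then $H^*_{\rm dR}([Y/GL_n])$ is a finitely generated $k$-algebra. In particular, so is $H^*_{\rm dR}(BG)$ for every finite $k$-group scheme $G$.
2. For such $G$, the $W$-algebra $H^*_{\rm crys}(BG/W)$ is finitely generated.
3. Let $\mathcal O_K$ be a complete discrete valuation ring of mixed characteristic with residue field $k$, and let $\mathfrak S=W[[u]]$ be a Breuil–Kisin prism for it. For every finite flat group scheme $G$ over $\mathcal O_K$, the prismatic cohomology $H^*_\Delta(BG/\mathfrak S)$ is a finitely generated $\mathfrak S$-algebra.

For example, (3) implies that one power of $u$ kills the $u$-power torsion in all degrees at once.

Now let $k$ be algebraically closed. Call a finite group scheme $E$ **elementary** if it is commutative and killed by $p$. Let $D(E)$ be the $k$-linear dual of $H^2_{\rm crys}(BE)$. By [M1], this is the covariant Dieudonné module of $E$, up to Frobenius twist. For an arbitrary finite group scheme $G$, define the sets
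$$D(G)=\varinjlim_{E\subset G\ \text{elementary}}D(E),\qquad X(G)=\operatorname{Hom}_{k\text{-alg}}\big(H^*_{\rm dR}(BG),k\big).$$
The colimit is over inclusions. We show in §3 that $X(E)=D(E)$ for elementary $E$. This gives a natural map $D(G)\to X(G)$, which is invariant under conjugation by $G(k)$.

**Theorem B.** For every finite group scheme $G$ over $k$, the map
$$D(G)/G(k)\longrightarrow X(G)$$
is bijective. The same holds with $H^*_{\rm crys}(BG/W)\otimes_Wk$ in place of $H^*_{\rm dR}(BG)$.

For connected $G$ the group $G(k)$ is trivial, so the cohomology ring recovers the "noncommutative Dieudonné module" $D(G)$ itself.

**Corollary C.**

1. A class in $H^*_{\rm dR}(BG)$ is nilpotent if and only if it is nilpotent on every elementary subgroup.
2. A homomorphism $G'\to G$ makes $H^*_{\rm dR}(BG')$ finite over $H^*_{\rm dR}(BG)$ if and only if its kernel has order prime to $p$.
3. If $G$ has height one, then $X(G)$ is in natural bijection with $\operatorname{Lie}G$, and $H^*_{\rm dR}(BG)$ has Krull dimension $\dim\operatorname{Lie}G$.
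4. If $G$ is the $r$-th Frobenius kernel of $GL_n$, then $X(G)$ is in natural bijection with the variety of commuting $n\times n$ matrices $(x_0,\dots,x_{r-1})$ satisfying $x_0^p=\dots=x_{r-2}^p=0$. The Krull dimension is the dimension of this variety.

In (3), coherent cohomology sees only the cone $x^{[p]}=0$ [SFB]. Also, unlike for abstract groups, the Krull dimension can exceed that of every elementary subgroup. The first Frobenius kernel of $SL_2$ gives dimension $3$, although for odd $p$ its elementary subgroups have order at most $p$.

### Sources of the method

Petrov's splitting of the de Rham complex of $BGL_n$ supplies the permanent cycles in §4 and the characteristic classes in §6. Section 5 adapts arguments of Quillen [Qu], Quillen–Venkov [QV] and Serre [Se]. Homotopy invariance fails here, so we use projective varieties and a reduction to stabilizers, which has a coherent analogue in [La]. Separating points by matrix-valued classes is an idea from [FS, SFB]. The transgression argument in §8 goes back to Golod [Go].

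## 2. Conventions and quoted results

Until §8, $k$ is algebraically closed. This suffices for Theorem A(1), by base change. Stacks are smooth and of finite type, and their cohomology is defined by smooth descent. If a finite group scheme $G\subset GL_n$ acts on a smooth affine scheme $U$, then
$$[U/G]=[Y/GL_n],\qquad Y=(GL_n\times U)/G,\tag{2.1}$$
and $Y$ is smooth and affine.

Write $R(\mathcal X)$ for the $E_\infty$-algebra $R\Gamma_{\rm dR}(\mathcal X)$ and $H(\mathcal X)$ for its cohomology. Write $X(\mathcal X)$ for the set of $k$-algebra maps $H(\mathcal X)\to k$. For $\mathcal X=BG$ we write $R(G)$, $H(G)$, $X(G)$, and $0\in X(G)$ denotes the augmentation. We use the Künneth and projective bundle formulas freely.

Since $R=R\Gamma_{\rm crys}\otimes^L_Wk$, there is a Bockstein derivation $\beta$. It commutes with the Frobenius $\varphi$. Define $\mathsf F$ on $X(\mathcal X)$ by
$$(\mathsf F\xi)(z)^p=\xi(\varphi z).$$

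Let $\mathcal K_{\mathcal X}$ be the de Rham complex, viewed as a quasi-coherent algebra on which functions act through their $p$-th powers. Its conjugate filtration is increasing and multiplicative, with $\operatorname{gr}_j=\Lambda^j\mathbb L_{\mathcal X}[-j]$.

We quote the following results.

**(Q1)** [M1]. If $E$ is commutative of $p$-power order, then $H^1_{\rm crys}(BE)=0$, and $M(E):=H^2_{\rm crys}(BE)$ is its contravariant Dieudonné module, up to Frobenius twist. For an abelian variety $\mathcal A$, the ring $H^*_{\rm crys}(B\mathcal A)$ is the symmetric algebra on $H^1_{\rm crys}(\mathcal A)$ placed in degree $2$.

**(Q2)** [To]. Let $L$ be a product of general linear groups, with Lie algebra $\mathfrak l$. For smooth affine $Y$, the complex $\Lambda^j\mathbb L_{[Y/L]}$ is
$$\Omega^j_Y\to\Omega_Y^{j-1}\otimes\mathfrak l^*\to\dots\to\mathcal O_Y\otimes S^j\mathfrak l^*,$$
in degrees $0,\dots,j$. We have $H^{>0}(L,S^j\mathfrak l^*)=0$ and $H(BGL_n)=k[c_1,\dots,c_n]$. The ring $H(\mu_p)$ is $k[c_1]$ tensored with an exterior algebra on one class of degree $1$ (see also [ABM]).

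**(Q3)** [TK]. If $GL_n$ acts on a finitely generated commutative $k$-algebra $S$, then $H^*(GL_n,S)$ is finitely generated. If $N$ is a finite equivariant $S$-module, then $H^*(GL_n,N)$ is finite over $H^*(GL_n,S)$.

**(Q4)** [Pe, §5, Theorem 5.1 and its proof]. For $L=GL_n$, the conjugate filtration of $\mathcal K_{BL}$ splits in the quasi-coherent derived category of $BL$. Thus there are maps
$$s_j:S^j\mathfrak l^*[-2j]\to\operatorname{Fil}_j\mathcal K_{BL}$$
lifting the identity of $\operatorname{gr}_j$.

**(Q5)** [Ep, Sc]. The ring $H(\mathcal X)$ is the cohomology of the mod $p$ crystalline structure sheaf, a sheaf of commutative $k$-algebras. It therefore has natural $p$-linear Steenrod operations $\mathrm P^i$ for $i\ge0$. They satisfy instability and the Cartan formula. We have $\mathrm P^0=\varphi$, and $\mathrm P^iz=z^p$ when $\deg z=2i$. For $p=2$ we write $\mathrm P^i=\mathrm{Sq}^{2i}$.

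We also use the Evens norm $\mathrm{Nm}:H^{2i}(\mathcal Y)\to H^{2in}(\mathcal X)$ for a finite étale cover $\mathcal Y\to\mathcal X$ of degree $n$. It is defined as in [Ev, Ch. 6], by pulling back the external power along $\mathcal X\to[\mathcal Y^n/\Sigma_n]$. It is multiplicative, transitive and compatible with base change, and it takes disjoint unions to products. The norm along $\mathcal X\to\mathcal X\times B(\mathbb Z/p)$ is the total Steenrod operation.

**(Q6)** [Qu]. The de Rham assertion of Theorem B holds for constant groups $\Gamma$, for which $H(\Gamma)=H^*(\Gamma,k)$.

## 3. Commutative groups

**Proposition 3.1.** Let $E$ be commutative of $p$-power order, and put $M=M(E)$.

1. $H(E)$ is free over $\operatorname{Sym}(M/p)$ on the squarefree monomials in a basis $a_i$ of $H^1(E)\cong M[p]$.
2. For any embedding of $E$ in an abelian variety $\mathcal A$, the image of $H^2(B\mathcal A)\to H^2(E)$ is $M/p$.
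3. $M/p$ is the space of primitive elements of $H^2(E)$.
4. $X(E)=(M/p)^\vee=D(E[p])$.

*Proof.* An embedding $E\subset\mathcal A$ exists by Raynaud's theorem [BBM, 3.1.1]. Put $\mathcal A'=\mathcal A/E$, so that $BE=[\mathcal A'/\mathcal A]$. The Hopf algebra map $H(\mathcal A')\to H(\mathcal A)$ is the exterior algebra of a linear map $f$ between spaces of equal dimension. The descent spectral sequence of $\mathcal A'\to BE$ therefore has
$$E_2=\operatorname{Cotor}_{H(\mathcal A)}(k,H(\mathcal A'))=\Lambda(\ker f)\otimes\operatorname{Sym}(\operatorname{coker}f),$$
with generators in bidegrees $(0,1)$ and $(1,1)$. Since $E_2^{s,0}=0$ for $s>0$, it degenerates.

Comparison with the spectral sequence of $B\mathcal A$ identifies $\operatorname{coker}f$ with the image of $H^2(B\mathcal A)$. This image lies in $M/p$ by (Q1). Its dimension is $\dim\ker f=\dim M[p]=\dim M/p$. This proves (1) and (2).

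The elements of $M/p$ are primitive. The classes $a_ia_j$ with $i<j$ have linearly independent reduced coproducts. This gives (3).

For odd $p$, (4) follows from (1). For $p=2$, each $a_i^2$ is primitive and so lies in $M/2$. Hence every point of $\operatorname{Sym}(M/2)$ again extends uniquely. ∎

The ring $H(B\mathcal A)$ is concentrated in even degrees. So (2) shows that **operations of odd degree vanish on $\operatorname{Sym}(M/p)$**.

By (Q1), $D$ is an exact equivalence from elementary groups to finite-dimensional vector spaces with semilinear operators $\mathsf F,\mathsf V$ satisfying $\mathsf{FV}=\mathsf{VF}=0$. Here $\mathsf F$ is as in §2 and corresponds to the Frobenius of the group, while $\mathsf V$ corresponds to its Verschiebung. Each $m\in D(E)$ generates a submodule, and hence determines a smallest subgroup of $E$ from which it comes. Thus $D(G)$ is the set of pairs $(E,m)$ with $E\subset G$ elementary and $m$ generating $D(E)$.

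## 4. Proof of Theorem A(1)

Let $L=GL_n$ and $\mathcal X=[Y/L]$, with projection $\pi:\mathcal X\to BL$. Put
$$S=\mathcal O(Y)\otimes\operatorname{Sym}\mathfrak l^*,\qquad \mathcal H=\bigoplus_jH^*(\mathcal X,\Lambda^j\mathbb L_{\mathcal X}).$$
By (Q2), after regrading, $\mathcal H$ is the $L$-cohomology of a bounded complex of finite equivariant $S$-modules, with terms $\Omega^i(Y)\otimes\operatorname{Sym}\mathfrak l^*$. By (Q3), it is finite over the finitely generated algebra $H^*(L,S)$.

The map $H^*(L,S)\to\mathcal H$ is induced by the maps $\pi^*\operatorname{gr}_j\mathcal K_{BL}\to\operatorname{gr}_j\mathcal K_{\mathcal X}$. By (Q4), these lift to $\operatorname{Fil}_j\mathcal K_{\mathcal X}$. So the image of $H^*(L,S)$ consists of permanent cycles of the conjugate spectral sequence.

The algebra of all permanent cycles is therefore an $H^*(L,S)$-submodule of $\mathcal H$, and so is a finitely generated algebra. Its quotient $\operatorname{gr}H(\mathcal X)$ is finitely generated too. The filtration is finite in each degree, so $H(\mathcal X)$ is finitely generated. The case of $BG$ follows from (2.1). ∎

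## 5. Every point comes from an elementary subgroup

### 5.1. Reduction to stabilizers

We first set up a test for supports. Suppose that $H(\mathcal X)$ is finitely generated, and that $\eta\in X(\mathcal X)$ is nonzero on a class $w$ of positive even degree. The grading gives an action of $k^\times$ on $X(\mathcal X)$. Choose homogeneous even classes $z_1,\dots,z_r$ cutting out the closure of the orbit of $\eta$. For an $R(\mathcal X)$-module $N$, put
$$N_\eta=\big(N/(z_1,\dots,z_r)\big)[w^{-1}],$$
where the quotient denotes an iterated cone. This is an exact functor of $N$.

For a module with finitely generated cohomology, taking the cone of $z$ intersects the support with $\{z=0\}$. This gives the following test.

> **(S)** Let $\mathcal Y\to\mathcal X$ be a map with $H(\mathcal Y)$ finitely generated. Let $N$ be an $R(\mathcal Y)$-module with $H^*(N)$ finite over $H(\mathcal Y)$. Then $N_\eta\ne0$ if and only if the support of $H^*(N)$ in $X(\mathcal Y)$ contains a point above $\eta$.

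**Proposition 5.1.** Let a finite group scheme $G$ act on a smooth connected projective variety $Y$. Suppose that $H([Y/G])$ is finitely generated. Then every $\eta\in X([Y/G])$ comes from $X(G_y)$ for some $y\in Y(k)$, where $G_y$ is the stabilizer.

*Proof.* The augmentation comes from any $y$, so assume that $\eta$ is not the augmentation.

Cover $Y$ by finitely many $G$-stable affine opens. Then $R([Y/G])$ is a finite limit of algebras $R([U/G])$ with $U$ affine. These have finitely generated cohomology by (2.1) and §4. By (S), $\eta$ lifts to a point $\eta'$ of $X(\mathcal U)$ for some $\mathcal U=[U/G]$.

Choose a Noether normalization $k[f_1,\dots,f_d]\subset\mathcal O(U)^G$. The $f_i^p$ are classes in $H^0(\mathcal U)$. After subtracting constants, we may assume $\eta'(f_i^p)=0$. By (S), the module
$$N=R(\mathcal U)/(f_1^p,\dots,f_d^p)$$
satisfies $N_{\eta'}\neq0$. Let $\mathcal Z\subset\mathcal U$ be the reduced zero locus of the $f_i$. It is a finite disjoint union of stacks $BG_y$, so it is smooth.

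Let $U_\bullet$ be the Čech nerve of the affine atlas in (2.1), and let $Z_\bullet\subset U_\bullet$ be the preimage of $\mathcal Z$. The map $\mathcal U\to\mathbb A^d$ is flat, so $N$ is the totalization of $\Omega^\bullet(U_\bullet)/(f_1^p,\dots,f_d^p)$. Put
$$J=\ker\big(\Omega^\bullet(U_\bullet)\to\Omega^\bullet(Z_\bullet)\big).$$
Locally, $J$ is generated by equations $t_1,\dots,t_d$ for $Z_n\subset U_n$ and by their differentials. A nonzero product of these generators contains at most $d$ differentials. Choose $a$ such that the $a$-th power of the ideal of $\mathcal Z$ lies in $(f_1^p,\dots,f_d^p)$. Then $J^{a+d}\subset(f_1^p,\dots,f_d^p)$ in every simplicial degree.

The powers of $J$ therefore give a finite filtration of $N$ whose graded pieces are $R(\mathcal Z)$-modules. Any such module $N'$ satisfies $N'_{\eta'}=N'\otimes_{R(\mathcal Z)}R(\mathcal Z)_{\eta'}$. Hence $R(\mathcal Z)_{\eta'}\ne0$, and (S) finishes the proof. ∎

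**Lemma 5.2.** Let $G\to Q$ be a surjection onto a group scheme of prime order. If $\xi\in X(G)$ maps to $0\in X(Q)$, then $\xi$ comes from the kernel.

*Proof.* The group $Q$ is constant cyclic, $\mu_p$ or $\alpha_p$, so it embeds in an elliptic curve $\mathcal A$. By (Q1), $H(B\mathcal A)=k[x_1,x_2]$. So $k=R(B\mathcal A)/(x_1,x_2)$ is a perfect $R(B\mathcal A)$-module.

For $\mathcal X\to B\mathcal A$, let $\Phi(\mathcal X)$ be the cone of
$$R(\mathcal X)\otimes_{R(B\mathcal A)}k\longrightarrow R(\mathcal X\times_{B\mathcal A}\mathrm{pt}).$$
We claim that $\Phi=0$. It satisfies smooth descent because $k$ is perfect as a module. If $\mathcal X\to B\mathcal A$ factors through the point, then $\Phi(\mathcal X)=R(\mathcal X)\otimes\Phi(\mathrm{pt})$ by Künneth.

The complex $\Phi(\mathrm{pt})$ is bounded. Since $H^0(\mathcal A^n)=k$ for all $n$, descent along $\mathrm{pt}\to B\mathcal A$ shows that its lowest nonzero cohomology group would also be one of $\Phi(B\mathcal A)$. But $\Phi(B\mathcal A)=0$. Thus $\Phi(\mathrm{pt})=0$, and the claim follows by descent.

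Let $G$ act on $\mathcal A$ by translation through $Q$. The claim gives $R([\mathcal A/G])=R(G)/(x_1,x_2)$. So $H([\mathcal A/G])$ is a finite $H(G)$-algebra with support $\{x_1=x_2=0\}$. This support contains $\xi$, so $\xi$ lifts to $X([\mathcal A/G])$. Every stabilizer is the kernel of $G\to Q$, and Proposition 5.1 applies. ∎

### 5.2. A commutativity criterion

**Lemma 5.3.** Let $1\to Z\to G\to Q\to1$ be a central extension, with $Q$ elementary and $Z=\alpha_p$ or $\mathbb Z/p$. If some $\xi\in X(G)$ maps to a generator $m$ of $D(Q)$, then $G$ is commutative.

*Proof.* Push the extension out along $Z\subset\mathbb G_a$. Since $Q$ is affine, the result is given by a cocycle $c\in\mathcal O(Q)^{\otimes2}$. Its class in $H^2(BQ,\mathcal O)$ vanishes on $BG$.

The commutator pairing $c(x,y)-c(y,x)$ is biadditive and is an alternating tensor. So it equals
$$\sum_{i<j}\lambda_{ij}(b_i\otimes b_j-b_j\otimes b_i),$$
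where $(b_i)$ is a basis of $\operatorname{Hom}(Q,\mathbb G_a)=H^1(BQ,\mathcal O)$. We must show that all $\lambda_{ij}$ vanish. The cocycle $c-\sum_{i<j}\lambda_{ij}b_i\otimes b_j$ is symmetric. Its class comes from the additive functor $\operatorname{Ext}^1(-,\mathbb G_a)$, and is therefore primitive.

The bottom step of the conjugate filtration gives a natural $p$-linear ring map $\iota:H^*(BQ,\mathcal O)\to H(Q)$, which is injective in degree $1$. Put $a_i=\iota(b_i)$ and $z_i=\beta a_i\in M(Q)$. The $z_i$ are linearly independent, because $p$ kills $M(Q)$. Each $z_i$ is pulled back from a finite subgroup of $\mathbb G_a$, whose Verschiebung is zero. So $z_i$ vanishes on $\mathsf VD(Q)$.

Let $(\mu_{ij})$ be the alternating matrix with $\mu_{ij}=\lambda_{ij}^p$ for $i<j$. Let $I$ be the kernel of $H(Q)\to H(G)$. By Proposition 3.1(3),
$$\sum_{i<j}\mu_{ij}a_ia_j+z\in I\quad\text{for some }z\in M(Q).$$
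Applying $\beta$ gives $\sum_{i,j}\mu_{ij}z_ia_j\in I$.

For $y\in M(Q)$ and $a\in H^1(Q)$, the Cartan formula and instability give
$$\mathrm P^{p^t}(y^{p^t}a)=y^{p^{t+1}}\varphi(a).$$
For $p=2$ this also uses that odd operations kill $y^{2^t}$. Apply $\mathrm P^1,\mathrm P^p,\dots,\mathrm P^{p^{r-1}}$ in turn, and then $\beta$. We obtain
$$\sum_{i,j}\mu_{ij}^{p^r}z_i^{p^r}\varphi^r(z_j)\in I\qquad(r\ge1).$$
Evaluate at $\mathsf F^s\xi$ and take $p^r$-th roots:
$$\sum_{i,j}\mu_{ij}\,z_i(\mathsf F^sm)\,z_j(\mathsf F^{s+r}m)=0\qquad(s\ge0,\ r\ge1).$$
The vectors $\mathsf F^sm$ span $D(Q)/\mathsf VD(Q)$. So the alternating form $\sum\mu_{ij}z_i\otimes z_j$ is zero, and all $\mu_{ij}$ vanish. ∎

### 5.3. Surjectivity in Theorem B

Let $\xi\in X(G)$. Replace $G$ by a minimal subgroup from which $\xi$ comes, and $\xi$ by a lift. Then $\xi$ comes from no proper subgroup. We show that $G$ is elementary.

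*Step 1: commutative quotients.* Let $Q$ be a commutative quotient of $G$, and let $m\in X(Q)$ be the image of $\xi$. If $m$ came from a proper subgroup $Q'$, then a prime order quotient of $Q/Q'$ would contradict Lemma 5.2. A factor of order prime to $p$ has trivial cohomology. So Proposition 3.1 shows that $Q$ is elementary and that $m$ generates $D(Q)$.

In particular, every nontrivial character $\chi$ has image $\mu_p$ and satisfies $\xi(c_1\chi)\ne0$. Thus the homomorphism $\chi\mapsto\xi(c_1\chi)$ is injective.

*Step 2: $G$ is nilpotent.* Let $V$ be a representation of dimension $n>0$, and let $\mathbb P(V)$ be its space of lines. Then
$$H([\mathbb P(V)/G])=H(G)[h]\Big/\Big(\sum_i(-1)^ic_i(V)h^{n-i}\Big),$$
where $h$ is the first Chern class of the tautological line. Each root $\lambda$ of this polynomial at $\xi$ gives a point $(\xi,\lambda)$. By Proposition 5.1, that point comes from a stabilizer, and the stabilizer must be $G$. So $\lambda=\xi(c_1\chi)$ for the character $\chi$ of some stable line in $V$.

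It follows that all simple representations are characters. By the Whitney formula, the roots at $\xi$ are the values $\xi(c_1\chi)$ for the composition factors $\chi$ of $V$. By Step 1, every composition factor of $V$ therefore occurs as a subrepresentation. Hence $\operatorname{Ext}^1_G(\chi,\chi')=0$ for $\chi\ne\chi'$.

A faithful representation thus splits into summands that each have just one simple constituent, up to multiplicity. So $G$ embeds in the product of a torus and a unipotent group. In particular, $G$ is nilpotent and its derived subgroup $G^{\rm der}$ is unipotent.

*Step 3: $G$ is commutative.* Suppose $G^{\rm der}\ne1$. By Step 2, $G$ has a noncommutative quotient that is a central extension of $G/G^{\rm der}$ by $\alpha_p$ or $\mathbb Z/p$. This contradicts Step 1 and Lemma 5.3. So $G$ is commutative, and it is elementary by Step 1. ∎

## 6. Separating points

### 6.1. A matrix-valued characteristic class

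Fix $q=p^N$ with $N\ge1$. For a vector bundle $V$ on $\mathcal X$, let $V^{(q)}$ be its pullback by the $N$-th power of absolute Frobenius. Put $H(\mathcal X;V)=H^*(\mathcal X,\mathcal K_{\mathcal X}\otimes V)$. Let $V_2$ be the representation $x\mapsto\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ of $\alpha_p$.

**Proposition 6.1.** Fix $b\ge2$. For vector bundles $V$ of rank at most $b$, there are classes
$$v(V)\in H^{2q}\big(\mathcal X;\operatorname{End}(V)^{(q)}\big),$$
compatible with pullback, with the following properties.

1. For every morphism $f:V\to V'$, we have $f^{(q)}v(V)=v(V')f^{(q)}$.
2. For line bundles, $v=\gamma c_1^q$ with a fixed $\gamma\in k^\times$.
3. The upper right entry of $v(V_2)$ is nonzero in $H^{2q}(\alpha_p)$.

*Proof.* Let $n=2b+q$ and $L=GL_n$. Compose the $q$-th power map $(\mathfrak l^*)^{(q)}\to S^q\mathfrak l^*$ with the map $s_q$ of (Q4). This gives a class on $BL$. By pullback, it gives a class $\theta(V)\in H^{2q}(\mathcal X;\operatorname{End}(V)^{(q)})$ for every bundle of rank $n$, invariant under isomorphisms of bundles.

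The class $\theta$ comes from $\operatorname{Fil}_q$. For a representation $\rho$ of a group $G$, project it to $\operatorname{gr}_q$ and take the fibre at the base point of $BG$. By construction, the result is
$$\big(x\mapsto d\rho(x)^{(q)}\big)\ \in\ S^q\big((\operatorname{Lie}G)^*\big)\otimes\operatorname{End}(V)^{(q)}.\tag{6.1}$$

We now correct $\theta$ to make it additive. Let $r\le2b$, and let $V,T$ be the universal bundles on $B(GL_r\times GL_{n-r})$. The class $\theta(V\oplus T)$ is invariant under scaling $V$, so it is block diagonal. By Künneth, its $V$-block is a polynomial $\theta(V;c(T))$ in the independent variables $c_1(T),\dots,c_q(T)$. The coefficients lie in $H(BGL_r;\operatorname{End}(V)^{(q)})$. Define
$$v(V)=\theta\big(V;c(V)^{-1}\big),$$
where $c$ denotes the total Chern class.

Comparing blocks of $\theta(V\oplus V'\oplus T)$ gives the polynomial identity
$$\theta(V\oplus V';c(T))=\theta(V;c(V')c(T))\oplus\theta(V';c(V)c(T)).$$
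Substituting $c(T)=c(V\oplus V')^{-1}$ gives $v(V\oplus V')=v(V)\oplus v(V')$. Invariance under the automorphism $1+f$ of $V\oplus V'$ now gives (1).

On $B(\mathbb G_m\times GL_{n-1})$, a class of degree $2q$ is determined by its image in $\operatorname{gr}_q$, by (Q2). By (6.1), the rank one block has image $x_{11}^q$. So it equals $\gamma c_1(V)^q$ with $\gamma\ne0$, independently of $T$. This gives (2).

Finally, $c(V_2)=1$, so $v(V_2)$ is a block of $\theta(V_2\oplus\mathcal O^{n-2})$. Since $\mathbb L_{B\alpha_p}=\mathcal O\oplus\mathcal O[-1]$, the complex $\operatorname{gr}_j\mathcal K_{B\alpha_p}$ lies in degrees $\ge2j-1$. Hence $H^{2q}(\operatorname{Fil}_q)=H^{2q}(\alpha_p)$. The upper right entry of (6.1) is nonzero, which proves (3). ∎

Suppose that $G$ has height at most $N$, and let $V$ be a representation of dimension at most $b$. Then $V^{(q)}$ is trivial. So, in a basis of $V$, the class $v(V)$ is a matrix with entries in $H^{2q}(G)$. Evaluate its entries at $\xi\in X(G)$ and take their $pq$-th roots. This gives an endomorphism
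$$v_\xi(V)\in\operatorname{End}_k(V)$$
independent of the basis. (The extra factor $p$ appears because functions act on $\mathcal K$ through $p$-th powers.) These endomorphisms commute with maps of representations. They are also compatible with restriction along homomorphisms between groups of height at most $N$.

**Lemma 6.2.** Let $\chi_0$ be the standard character of $\mu_p$. If $\xi\in X(\alpha_p\times\mu_p)$ has nonzero first component, then the upper right entry of $v_\xi(V_2\boxtimes\chi_0)$ is nonzero.

*Proof.* Let $y\in H^{2q}(\alpha_p\times\mu_p)$ be the corresponding entry of $v$. The group $k^\times$ acts on $\alpha_p$ by scaling. Scaling changes $V_2$ by conjugation with a diagonal matrix, so $y$ is an eigenvector.

The action on $M(\alpha_p)=kz$ is through a faithful character $\psi$. By Proposition 3.1, the action on the line $H^j(\alpha_p)$ is through $\psi^{\lceil j/2\rceil}$. The $z^q$-component of $y$ is nonzero by Proposition 6.1(3). Hence
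$$y\in k^\times z^q+H^{2q-1}(\alpha_p)\otimes H^1(\mu_p).$$
The second summand is nilpotent by (Q2), and $\xi(z)\ne0$. ∎

### 6.2. Injectivity for connected groups

Let $G$ be connected, of height at most $N$. Suppose that $(E_1,m_1)$ and $(E_2,m_2)$ in $D(G)$ have the same image $\xi$. Then $\mathsf F^sm_1$ and $\mathsf F^sm_2$ have the same image for all $s$, and both are zero for $s=N$. By descending induction on $s$, it suffices to treat the case
$$\mathsf Fm_1=\mathsf Fm_2.\tag{6.2}$$

Let $E\subset E_1\times E_2$ be the subgroup generated by $e=(m_1,m_2)$, with projections $\rho_1,\rho_2:E\to G$. We must show that $\rho_1=\rho_2$. Write $E=E_u\times E_t$, with $E_u$ unipotent and $E_t$ diagonalizable. Choose a faithful representation $V$ of $G$, and take $b\ge\max(2,\dim V,|E|)$. Then
$$\tau:=v_\xi(V)=v_e(\rho_1^*V)=v_e(\rho_2^*V).$$

*The diagonalizable part.* Decompose $\rho_i^*V$ into weight spaces for $E_t$. By Proposition 6.1(1), $\tau$ preserves every $E$-subrepresentation. By Proposition 6.1(2), it acts on a composition factor $\chi$ by $(\gamma\,e(c_1\chi)^q)^{1/pq}$. These scalars are distinct for distinct $\chi$, because $e$ generates $D(E)$.

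So the weight space $V_\chi$ is a generalized eigenspace of $\tau$, and it does not depend on $i$. Thus $\rho_1=\rho_2$ on $E_t$.

*The unipotent part.* Assume $E_u\ne1$, and fix $\chi$. Let $kE_u$ be the group algebra. For representations $T$ of $E_u$ of dimension at most $b$, the endomorphism $v_e(T\otimes\chi)$ is natural in $T$. The regular representation is among these. By Yoneda's lemma, the endomorphism is the action of a single element $w\in kE_u$. In particular,
$$\rho_1(w)=\tau=\rho_2(w)\quad\text{on }V_\chi.$$

Let $E'\subset E_u$ be the subgroup generated by $\mathsf Fe$, so that $D(E')=\mathsf FD(E_u)$. By (6.2), $\rho_1=\rho_2$ on $E'$. It remains to show that $w$ and $kE'$ generate the algebra $kE_u$.

This algebra is commutative and local, and the dual of its cotangent space is $\operatorname{Hom}(E_u,\mathbb G_a)$. The quotient of $D(E_u)$ by the images of $\mathsf F$ and $\mathsf V$ is one-dimensional. It defines a surjection $a:E_u\to\alpha_p$. Every homomorphism $E_u\to\mathbb G_a$ that kills $E'$ is a multiple of $a$, since $\mathbb G_a$ has zero Verschiebung. So we only need $\langle a,w\rangle\ne0$.

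This number is the upper right entry of $w$ acting on $a^*V_2$, that is, of $v_e(a^*V_2\otimes\chi)$. It is nonzero by Lemma 6.2, applied to the image of $e$ under $(a,\chi):E\to\alpha_p\times\mu_p$.

Thus the two actions of $E_u$ agree on every $V_\chi$, and $\rho_1=\rho_2$. ∎

### 6.3. Injectivity in general

Write $G=G^0\rtimes\Gamma$ with $\Gamma=G(k)$. Suppose that $(E_1,m_1)$ and $(E_2,m_2)$ have the same image in $X(G)$. Each $E_i$ is the product $E_i^0\times E_i(k)$.

Project to $X(\Gamma)$ and apply (Q6). After conjugating, we may assume that $E_1(k)=E_2(k)=:A$. Put $G_A=G^0\rtimes A$, and let $\eta_i\in X(G_A)$ be the image of $m_i$. The image of $\eta_i$ in $X(A)$ comes from no proper subgroup.

*Step 1: $\eta_2$ lies in the $N_\Gamma(A)$-orbit of $\eta_1$.* Suppose not. Let $\sigma$ be the product of the Bocksteins of all nonzero homomorphisms $A\to\mathbb F_p$. It restricts to zero on proper subgroups of $A$, and $\eta_2(\sigma)\ne0$. Choose a possibly inhomogeneous $f\in H^{\rm ev}(G_A)$ such that $1+\sigma f$ vanishes at $\eta_2$ but nowhere on the orbit of $\eta_1$.

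Write $H(B(G_A\times\mathbb G_m))=H(G_A)[t]$. For $t_0\in k^\times$ and large $d$, define the homogeneous class
$$y=t^d+\sum_j(\sigma f)_{2j}\,t_0^{\,j}\,t^{d-j}.$$
At $t=t_0$ it equals $t_0^d(1+\sigma f)$. Take its norm to $G\times\mathbb G_m$ and restrict back to $G_A\times\mathbb G_m$. The result is a product over the double cosets $AgA$.

If $g$ normalizes $A$, the factor is $g^*y$. Otherwise $\sigma$ vanishes on the relevant intersection, so the factor is the $d$-th power of a norm of $t$. That norm is a monic polynomial in $t$, independent of $t_0$ and $d$. Choose $t_0$ so that these finitely many polynomials are nonzero at $(\eta_1,t_0)$.

Then $\mathrm{Nm}(y)$ vanishes at $(\eta_2,t_0)$ but not at $(\eta_1,t_0)$. These points have the same image for $G\times\mathbb G_m$, which is a contradiction.

After conjugating again, we may assume $\eta_1=\eta_2$. Then $m_i=(m_i^0,m_A)$ with a common $m_A\in D(A)$.

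*Step 2: $m_1^0=m_2^0$.* Let $|A|=p^a$, and let $E$ be any connected elementary group. The norm from $E$ to $E\times A$ is additive, because the transfers from proper subgroups of $A$ vanish.

For $a=1$ and $z\in M(E)$, this norm is $z^p\pm x^{p-1}\varphi(z)$, where $x$ is the standard generator of $H^2(A)$. This follows from (Q5) and the vanishing of odd operations on $z$. By transitivity and induction on $a$,
$$\mathrm{Nm}(z)=\sum_{j=0}^a r_j\,(\varphi^jz)^{p^{a-j}},\qquad r_0=1,$$
with classes $r_j\in H^{\rm ev}(A)$ independent of $E$ and $z$. Put
$$\Theta=\sum_{j=0}^a r_j(m_A)^{1/p^a}\,\mathsf F^j.$$
Since $\mathsf F$ is nilpotent, $\Theta$ is a bijection of $D(E)$. It is natural in $E$, so it induces a bijection of $D(G^0)$. For $m\in D(E)$ and $z\in M(E)$ we have
$$\mathrm{Nm}(z)(m,m_A)=z(\Theta m)^{p^a}.$$
Both sides are additive and multiplicative in $z$. The $p$-th power of any even class lies in $\operatorname{Sym}M(E)$. So the formula holds for all homogeneous even $z\in H(E)$.

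Now let $z\in H(G^0)$ be homogeneous and even, and take its norm to $G_A$. Base change to $E_i^0\times A$ gives
$$z(\Theta m_i^0)^{p^a}=\eta_i(\mathrm{Nm}\,z).$$
The right side does not depend on $i$. Thus $\Theta m_1^0$ and $\Theta m_2^0$ have the same image in $X(G^0)$. They are equal by §6.2, and so $m_1^0=m_2^0$.

This proves Theorem B for de Rham cohomology. The crystalline version follows from Lemma 8.2 below. ∎

## 7. Proof of Corollary C

Part (1) follows from Theorems A and B and the Nullstellensatz.

For (2), the map of graded rings is finite exactly when only $0\in X(G')$ maps to $0\in X(G)$. By Theorem B, this means that the kernel has no nontrivial elementary subgroup. A nonzero Lie algebra element generates such a subgroup, and so does a point of order $p$. Hence the condition says that the kernel has order prime to $p$.

For (3) and (4), let $G$ have height at most $r$. Let $W_r$ be the group of Witt vectors of length $r$, and consider the Hopf algebra
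$$B_r=\mathcal O(W_r[p])=k[x_0,\dots,x_{r-1}]/(x_0^p,\dots,x_{r-2}^p).$$
Dieudonné theory is compatible with Cartier duality [Fo, Ch. III]. For elementary $E$ of height at most $r$, this gives a natural bijection $D(E)\cong\operatorname{Hom}(E^\vee,W_r[p])$. The image of any Hopf map $B_r\to kG$ is the group algebra of an elementary subgroup. Therefore
$$X(G)\cong D(G)\cong\operatorname{Hom}_{\rm Hopf}(B_r,kG).$$

For $r=1$, this is the space of primitive elements of $kG$, which is $\operatorname{Lie}G$. For the Frobenius kernel of $GL_n$, it is the set of $B_r$-module structures on $k^n$. Indeed, every finite subscheme of $W_r[p]$ lies in a finite subgroup $E^\vee$. So every such module is a representation of an elementary group $E$ of height at most $r$.

It remains to compare dimensions. Apply these bijections over an algebraically closed extension $k'/k$ of infinite transcendence degree. They are $\operatorname{Aut}(k'/k)$-equivariant. For a $k'$-point of a $k$-variety, the fixed field of its stabilizer is the perfect closure of its residue field. So the bijections preserve transcendence degrees, and hence dimension. ∎

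## 8. Crystalline and prismatic cohomology

Let $\Lambda$ be $W$ or $\mathfrak S$, and let $C$ be the crystalline or prismatic cohomology complex of $BG$. We use base change and the crystalline comparison from [BS]. We use Chern classes and the projective bundle formula from [BL], after trivializing the Breuil–Kisin twist.

The complex $C$ is derived complete, and $C\otimes^L_\Lambda k$ is $R(G_k)$ up to Frobenius twist. Hence each $H^i(C)$ is a finite $\Lambda$-module.

Finite generation of algebras descends along faithfully flat maps. In the crystalline case we may therefore assume that $k$ is algebraically closed. In the prismatic case, let $K'$ be a finite extension of the completed maximal unramified extension of $K$. The Breuil–Kisin prisms of $K$ and $K'$ both map faithfully flatly to the same $A_{\rm inf}$ [BMS, Lemma 4.30]. The two cohomology rings agree after base change to $A_{\rm inf}$. So we may assume that $k$ is algebraically closed and that $G_K$ is constant.

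### 8.1. Passing from mod $p$ to integral coefficients

**Lemma 8.1.** There is an $n$ such that $|G|^n$ kills $H^i(C)$ for all $i>n$.

*Proof.* Embed $G$ in $GL_r$, and put $n=r^2$ and $d=|G|$. Let $G$ act by left multiplication on $Y=\mathbb P(\mathrm{Mat}_r\oplus\mathcal O)=\mathbb P^n$. The open substack $\mathcal U_0=GL_r/G$ of $[Y/G]$ is a smooth affine scheme of relative dimension $n$. Its cohomology vanishes above degree $n$.

The complement of $GL_r$ in the special fibre of $Y$ has dimension $n-1$. So for general linear forms $\ell_1,\dots,\ell_n$, it does not meet $\bigcap_jG(k)\cdot\{\ell_j=0\}$. The norm of $\ell_j$ along the finite flat map $Y\to[Y/G]$ is a section of $\mathcal O(d)$. Let $\mathcal U_j$ be its nonvanishing locus. Then $\mathcal U_0,\dots,\mathcal U_n$ cover the special fibre of $[Y/G]$.

Put $h=c_1(\mathcal O(1))$. The class $d\cdot h$ vanishes on $\mathcal U_1,\dots,\mathcal U_n$. A class $\alpha\in H^i(C)$ with $i>n$ vanishes on $\mathcal U_0$. Multiplying lifts to relative cohomology gives $d^n\alpha h^n=0$ on $[Y/G]$. The projective bundle formula then gives $d^n\alpha=0$. ∎

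**Lemma 8.2.** Every class of positive even degree in $H^*(C/p)$ has a $p^s$-th power that lifts to $H^*(C)$. If $H^*(C/p)$ is a finitely generated $\Lambda$-algebra, then so is $H^*(C)$.

*Proof.* The obstruction to lifting from $C/p^j$ to $C/p^{j+1}$ is a derivation with values in $H^*(C/p)$. It kills $p$-th powers of even classes. So $z^{p^s}$ lifts to $C/p^{s+1}$. Its boundary in $H^*(C)$ is therefore divisible by $p^s$. By Lemma 8.1, this boundary vanishes for large $s$.

If $H^*(C/p)$ is finitely generated, it follows that it is finite over $\Lambda[z_1,\dots,z_r]$ for some classes $z_j\in H^*(C)$ of positive even degree. So is its submodule $H^*(C)/p$. Nakayama's lemma in each degree shows that $H^*(C)$ is finite over $\Lambda[z_1,\dots,z_r]$. ∎

Together with §4, this proves Theorem A(2). It also shows that $H^*_{\rm crys}(BG)/p\subset H(G)$ induces a bijection on $k$-points, which completes Theorem B.

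### 8.2. Proof of Theorem A(3)

Write $\mathsf h^*$ for prismatic cohomology mod $p$, a graded algebra over $k[[u]]$. By Lemma 8.2, it suffices to show that $\mathsf h^*(BG)$ is noetherian.

*Reduction to $p$-groups.* Let $G_p\subset G$ be the flat closure of a Sylow $p$-subgroup of $G_K$. The scheme $G/G_p$ is finite flat of rank prime to $p$. The connected components of its special fibre all have the same length, which is a power of $p$. Hence $G/G_p$ is étale.

The trace along $BG_p\to BG$ makes $\mathsf h^*(BG)$ a direct summand of $\mathsf h^*(BG_p)$ as a module over itself. So it is noetherian if $\mathsf h^*(BG_p)$ is. We may therefore assume that $G_K$ is a $p$-group.

We prove the following statement by induction on $|G|$.

> $(*)$ The classes of positive degree in $\mathsf h^*(BG)$ have no common zero in $X(G_k)$ other than $0$.

This implies finite generation. Indeed, by $(*)$ and Theorem A(1), $H(G_k)$ is finite over a subalgebra generated by finitely many such classes. So is its submodule $\mathsf h^*(BG)/u$, and Nakayama's lemma applies in each degree.

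The statement $(*)$ is clear for the trivial group. Otherwise, let $Z\subset G$ be the flat closure of a central subgroup of order $p$ in $G_K$. It is central, by flatness. Put $Q=G/Z$, with projection $\pi:BG\to BQ$.

By induction, a common zero maps to $0\in X(Q_k)$. By Theorem B, it therefore comes from the line $X(Z_k)=M(Z_k)^\vee$. So it suffices to find $x\in\mathsf h^2(BZ)$ whose reduction spans $M(Z_k)$, and such that some power of $x$ extends to $BG$.

*A transgressive class.* Embed $Z$ in an abelian scheme $\mathcal A$ over $\mathcal O_K$ [BBM, 3.1.1]. Consider the smooth higher stack $B^2\mathcal A$. The descent spectral sequence of $\mathrm{pt}\to B^2\mathcal A_k$ has
$$E_2=\operatorname{Cotor}_{H(B\mathcal A_k)}(k,k).$$
By (Q1), its only term in total degrees $1$ through $4$ is $H^2(B\mathcal A_k)$, in bidegree $(1,2)$. Thus $H^4(B^2\mathcal A_k)=0$, and the suspension map $H^3(B^2\mathcal A_k)\to H^2(B\mathcal A_k)$ is an isomorphism.

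By derived Nakayama, $\mathsf h^4(B^2\mathcal A)=0$. Hence $\mathsf h^3(B^2\mathcal A)\to H^3(B^2\mathcal A_k)$ is surjective. By Proposition 3.1(2), we can choose a class in $\mathsf h^3(B^2\mathcal A)$ whose suspension restricts to a class $x\in\mathsf h^2(BZ)$ with reduction spanning $M(Z_k)$.

The central extension identifies $BG$ with the fibre of a map $BQ\to B^2Z$. Pull the chosen class back along $BQ\to B^2Z\to B^2\mathcal A$, obtaining $y_0\in\mathsf h^3(BQ,\mathrm{pt})$. Let $\delta$ be the connecting map of the pair $(BG,BZ)$. Naturality of suspension gives
$$\delta x=\pm\pi^*y_0\quad\text{in }\mathsf h^3(BG,BZ).$$

*A power of $x$ extends.* The power operations of $E_\infty$-algebras over $\mathbb F_p$ commute with $\pi^*$, and with $\delta$ up to sign. Put $y_{i+1}=\mathrm P^{p^i}y_i$. Then
$$\delta(x^{p^i})=\pm\pi^*y_i\qquad(i\ge0).$$
The ring $\mathsf h^*(BQ)$ is noetherian by induction. So for some $s$ we have $y_s=\sum_{i<s}a_iy_i$, with $a_i\in\mathsf h^*(BQ)$ of positive degree. Each $\pi^*a_i$ restricts to zero on $BZ$. Since $\delta$ is $\mathsf h^*(BG)$-linear,
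$$\delta(x^{p^s})=\sum_{i<s}\pm\,\delta\big((\pi^*a_i)|_{BZ}\cdot x^{p^i}\big)=0.$$
Hence $x^{p^s}$ extends to $BG$. This proves $(*)$ and Theorem A(3). ∎
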